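\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{{\rm x}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boO}{\mathcal{O}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\boU}{\mathcal{U}}
\newcommand{\sU}{\mathsf{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\title{On the Korteweg-de Vries approximation of water waves:\\ undular bores and long times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We justify the Korteweg-de Vries approximation of the full two-dimensional gravity water wave equations in two regimes which are out of reach of the Gronwall lemma. For waves of amplitude $a$ and of any length between $a^{-1/2}$ and $a^{-1+\gamma}$, the approximation holds in the uniform norm long after the breaking time of the Burgers equation. Water waves therefore develop the dispersive shocks, or undular bores, of the Korteweg-de Vries equation with small dispersion. For waves of amplitude $\eps^2$ and length $\eps^{-1}$, the error grows linearly in time, and the approximation holds up to times $\eps^{-5+\gamma}$, instead of $\eps^{-3}|\log \eps|$. The proof rests on a polynomial bound for the differential of the Korteweg-de Vries flow.
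\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

This paper deals with the water wave equations over a flat bottom, with unit depth and gravity,
\begin{equation}
\label{WW}\tag{WW}
\pa_t \eta = G(\eta)\psi, \qquad \pa_t \psi + \eta + \frac12 (\pa_\x \psi)^2 - \frac{(G(\eta)\psi + \pa_\x \eta\, \pa_\x \psi)^2}{2(1 + (\pa_\x \eta)^2)} = 0 \quad {\rm on} \ \R \times \R.
\end{equation}
Here $G(\eta)\psi = (\pa_y \Phi - \pa_\x \eta\, \pa_\x \Phi)|_{y = \eta}$, where $\Phi$ is harmonic in $\{-1 < y < \eta\}$, equals $\psi$ on the surface and satisfies $\pa_y \Phi = 0$ on the bottom. We take $\eta$ and $v = \pa_\x \psi$ as unknowns, and use the Cauchy theory in the following form.

\begin{prop}[{\cite[Chapter 4]{Lannes}, \cite[Theorem 1]{HIT}}]
\label{Cauchy}
There exist $s_0 \in \mathbb{N}$ and $\delta_0 > 0$ with the following property. A datum $(\eta, v)$ in $H^\infty(\R)$ with $H^{s_0}$-norm less than $\delta_0$ generates a unique smooth solution to \eqref{WW} with values in $H^\infty(\R)$, which can be continued as long as this norm stays below $\delta_0$. The energy $\int \eta^2 + \iint |\nabla \Phi|^2$ is conserved.
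\end{prop}

We consider waves of small amplitude $a$ and large length $L$, and set
$$\ell = a^{1/2} L,$$
so that $\ell^2$ is the Ursell number. The right and left going waves, and their rescaled versions, are
$$u_\pm = \frac92 (\eta \pm v), \qquad u_\pm(\x, t) = a\, \sU^\pm \Big( \frac{\x \mp t}{L}, s \Big), \qquad s = \frac{a t}{6 L}.$$
Formally, $\sU^\pm$ is close to the solution $\boU^\pm$, with the same initial value, to
\begin{equation}
\label{KdVl}\tag{KdV$_\ell$}
\pm \pa_s \boU^\pm + \boU^\pm \pa_x \boU^\pm + \ell^{-2} \pa_x^3 \boU^\pm = 0.
\end{equation}
Following B\'ethuel, Gravejat, Saut and Smets \cite{BGSS}, we control the interaction of the two waves through the norm $\| f \|_{\boM} = \sup_{x_1, x_2} | \int_{x_1}^{x_2} f |$. Our main result is

\begin{theorem}
\label{main}
Let $0 < \gamma < 1$. There exists an integer $N$ such that, for any $K_0 > 0$, the following holds with positive constants $a_1$ and $K$ depending only on $\gamma$ and $K_0$. Assume that $a \leq a_1$, $\ell \geq 1$, and that the initial datum belongs to $H^\infty(\R)$ and satisfies
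\begin{equation}
\label{hyp}
\| \sU^\pm(\cdot, 0) \|_{H^{N + 1}} + \| \sU^\pm(\cdot, 0) \|_{\boM} \leq K_0.
\end{equation}
Then the solution to \eqref{WW} exists at all times such that
\begin{equation}
\label{times}
a \ell^2 (1 + |s|) \leq a^\gamma,
\end{equation}
and at these times it satisfies
\begin{align}
\label{errinf}
\| \sU^\pm(\cdot, s) - \boU^\pm(\cdot, s) \|_{L^\infty} & \leq K a \ell^{2 + \gamma} (1 + |s|),\\
\label{err2}
\| \sU^\pm(\cdot, s) - \boU^\pm(\cdot, s) \|_{L^2} & \leq K a \ell^{2 + \gamma} (1 + |s|) \log(2 + |s|).
\end{align}
\end{theorem}

\begin{remark}
The classical long-wave regime is $a = \eps^2$, $L = \eps^{-1}$, that is $\ell = 1$. The uniform error is then at most $K \eps^2 (1 + \eps^3 |t|)$, for $|t| \leq \eps^{-5 + 2\gamma}$. The exponent $5$ is the natural limit. Indeed, $\sqrt{\xi \tanh \xi} = \xi - \frac16 \xi^3 + \frac{19}{360} \xi^5 + \dots$, so that for the linearized equations the $L^2$ error is of exact order $\eps^2 |s|$ when $1 \ll |s| \ll \eps^{-2}$, and of order one when $t \sim \eps^{-5}$.
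\end{remark}

When $\ell \to \infty$, equation \eqref{KdVl} is a small dispersion limit. Once the Burgers equation has formed a shock, its solutions carry oscillations of amplitude one and length $\ell^{-1}$. This is the accepted model of an undular bore \cite{Peregrine,GuPi}. Theorem \ref{main} shows that the Euler equations produce these oscillations, crest by crest.

\begin{cor}
\label{bore}
Let $0 < \delta < \frac12$, let $\phi$ be a Schwartz function, and take $\eta = v = \frac{a}{9} \phi(\x/L)$ at $t = 0$, with $a^{-1/2} \leq L \leq a^{-1 + \delta}$. For $a$ small enough, the solution to \eqref{WW} exists for $|s| \leq a^{-\delta/2}$, and
$$\| \sU^+(\cdot, s) - \boU^+(\cdot, s) \|_{L^2 \cap L^\infty} + \| \sU^-(\cdot, s) \|_{L^2 \cap L^\infty} \leq K(\delta, \phi)\, a^{\delta/2}.$$
\end{cor}

The known descriptions of $\boU^+$ as $\ell \to \infty$ thus pass to \eqref{WW}, up to this error. For the single positive humps considered by Lax and Levermore \cite{LaLe}, the weak limit of the water wave after breaking is the Lax-Levermore solution (see Remark \ref{weak}), and not the entropy solution to the Burgers equation. For pointwise asymptotics, see for instance \cite{ClGr}. The range of lengths goes from the Korteweg-de Vries scaling up to the Camassa-Holm scaling $L \sim a^{-1}$ of \cite{CoLa}, which is excluded. We do not claim that this upper limit is optimal, and we do not reach $\gamma = 0$.

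Let us compare with earlier results. For $\ell$ and $s$ bounded, the approximation was justified by Craig \cite{Craig} for one wave, and by Schneider and Wayne \cite{ScWa} for two. Sharp error estimates and corrections are in \cite{BCL,Wright,ASL}, and a second order normal form is in \cite{Bambusi}. For the Gross-Pitaevskii equation, the error bound $K \eps^2 e^{K|s|}$ was proved for all times in \cite{BGSS}, under an assumption like \eqref{hyp}. This estimate is our starting point. The exponential factor comes from the Gronwall lemma and restricts $s$ to logarithmic times, as it also does in the recent works \cite{KhPe,HoJa} on model equations. For large $\ell$, the same argument costs a factor $e^{K \ell}$ after breaking, so that it only allows $\ell \lesssim |\log a|$. Finally, the cubic lifespan bound of \cite{HIT} corresponds here to $|s| \lesssim \ell^{-2}$.

Our second result removes the exponential factor. Let $S_\tau$ be the flow of
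\begin{equation}
\label{KdV}\tag{KdV}
\pa_\tau U = \boK(U) \equiv - \pa_x^3 U - U \pa_x U.
\end{equation}
It is a smooth map of $H^k(\R)$ for any $k \geq 1$ (see \cite{KPV}). We give $\pa_x^j U$ the \emph{weight} $j + 2$, weights being added in products. We denote by $I_j(U) = \int (\pa_x^j U)^2 + \dots$ the conserved quantity of \eqref{KdV} whose density is a polynomial of weight $2j + 4$.

\begin{theorem}
\label{stab}
Let $m \geq 2$ be even, $R \geq 1$, and $U, \varphi \in H^\infty(\R)$. Assume that
\begin{equation}
\label{class}
R^{-1} \| U \|_{H^m} + \| U \|_{W^{m, \infty}} + I_m(U) \leq K_0.
\end{equation}
There exists $K$, depending only on $m$ and $K_0$, such that for any $\tau \in \R$,
\begin{align*}
\| dS_\tau(U) \varphi \|_{L^\infty} & \leq K R^{1 + 2/m} (1 + |\tau|) \| \varphi \|_{H^m},\\
\| dS_\tau(U) \varphi \|_{L^2} & \leq K R^2 (1 + |\tau|) \log(1 + R + |\tau|) \| \varphi \|_{H^m}.
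\end{align*}
\end{theorem}

Differentiating a soliton with respect to its speed shows that linear growth does occur.

\subsection{Some elements in the proofs}

Theorem \ref{stab} comes from a positivity property of the tau function. For $U$ in the Schwartz class, set
$$\theta[U](x) = \frac{1}{12} \int_x^\infty (y - x) U(y)\, dy, \qquad \text{so that } U = 12\, \pa_x^2 \theta[U].$$

\begin{prop}
\label{Laplace}
Let $U, \varphi \in C_c^\infty(\R)$, $x \in \R$ and $\tau > 0$. There exists a positive measure $\pi$ on $\R$ such that, for any $c \in \R$,
$$\exp \theta[S_\tau(U + c \varphi)](x) = \int_\R e^{c \xi}\, d\pi(\xi).$$
\end{prop}

The closest result we know is due to Quastel and Rodriguez \cite{QuRo}, who represent tau functions in terms of the initial potential by means of non-intersecting paths. We give a direct proof by approximating the flow with Darboux transformations, a device from the Sato theory (see \cite{Kotani}). Proposition \ref{Laplace} turns a bound for real $c$ into a bound on a complex disc, and Theorem \ref{stab} then follows from the Cauchy formula. We also need the next inequality, which combines the trace formulae of \cite{ZaFa} and \cite{GeSi,GHS}.

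\begin{lemma}
\label{sup}
If $m \geq 2$ is even, then $\| U \|_{L^\infty}^{m + 3/2} \leq K(m) I_m(U)$ for any $U \in H^m(\R)$.
\end{lemma}

We turn to Theorem \ref{main}. By the symmetries $(\x, v) \mapsto (-\x, -v)$ and $(t, v) \mapsto (-t, -v)$, it is enough to consider $\sU^+$ and $s \geq 0$. By \eqref{times}, we may assume that $a \ell^2 \leq a^\gamma$. We work at the scale of the oscillations, slightly refined. Fix an even integer $m \geq 8/\gamma$ and set
$$\Lambda = \ell^{1/m}, \quad \eps = \Lambda a^{1/2}, \quad R = \ell^{1/2}, \quad x = \eps(\x - t), \quad \tau = \frac{\eps^3 t}{6} = \Lambda^3 \ell s, \quad (U, V)(x, \tau) = \frac{(u_+, u_-)(\x, t)}{\eps^2}.$$
Since $\Lambda \leq a^{-\gamma/16}$, the parameter $\eps$ tends to $0$ with $a$, and \eqref{times} gives $\eps^2 \ell (1 + \tau) \leq \Lambda^5 a^\gamma \leq \eps^\gamma$. It is therefore enough to work on $[0, T]$, where
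\begin{equation}
\label{T}
\eps^2 \ell (1 + T) = \eps^\gamma.
\end{equation}
From now on, constants in $\lesssim$ do not depend on $a$, $L$ or time. The initial values $(U^0, V^0)$ are $\Lambda^{-2} \sU^\pm(x/(\Lambda \ell), 0)$, so that \eqref{hyp} yields, for $m \leq j \leq N$,
\begin{equation}
\label{data}
\| U^0 \|_{L^\infty} \lesssim 1, \quad \| U^0 \|_{L^2} \lesssim R, \quad \| \pa_x U^0 \|_{H^N} \lesssim \frac1R, \quad \| U^0 \|_{\boM} \lesssim \ell, \quad |I_j(U^0)| \lesssim \frac{\ell}{\Lambda^{2j + 3}} \leq \frac1\ell,
\end{equation}
and the same for $V^0$. The first task is to propagate bounds up to time $T$.

\begin{prop}
\label{Bounded}
Let $l \in \mathbb{N}$. If \eqref{hyp} holds with $N$ large enough in terms of $l$ and $\gamma$, and if $a$ is small enough, then the solution exists for $0 \leq \tau \leq T$, and
$$\| (U, V) \|_{W^{l, \infty}} + R^{-1} \| (U, V) \|_{H^l} + I_m(U) \lesssim 1.$$
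\end{prop}

In \cite{BGSS}, such bounds come from integrability, which is not available here. For the highest derivatives, we use instead the fact that short waves are slower than long ones. They cross the long wave only once, and a weight built on the momentum density measures this. The argument combines the good unknown and the ghost weight of Alinhac \cite{Al1,Al2}, and is related to the interaction Morawetz estimates of Ifrim and Tataru \cite{IfTa}. Lower derivatives are controlled by corrections of the quantities $I_j$.

The second task is to improve the equation for $U$. Recall that the vector field
$$\boK_5(U) = \pa_x^5 U + \frac53 U \pa_x^3 U + \frac{10}{3} \pa_x U \pa_x^2 U + \frac56 U^2 \pa_x U$$
commutes with $\boK$, so that $dS_\tau(U) \boK_5(U) = \boK_5(S_\tau U)$.

\begin{prop}
\label{Normal}
Assume \eqref{hyp} with $N$ large enough in terms of $\gamma$, and $a$ small enough. There exist a universal constant $c_5$ and $Q \in C^\infty([0, T], H^\infty(\R))$, satisfying \eqref{class} with a uniform constant, such that
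$$\pa_\tau Q = \boK(Q) + c_5 \eps^2 \boK_5(Q) + r,$$
with
\begin{gather}
\label{N1}
\| Q(0) - U^0 \|_{H^m} + \int_0^T \| r \|_{H^m}\, d\tau \lesssim \eps^2 R,\\
\label{N2}
\| Q(\tau) - U(\tau) \|_{L^\infty} + R^{-1} \| Q(\tau) - U(\tau) \|_{L^2} \lesssim \eps^2 (\ell + \tau).
\end{gather}
\end{prop}

The terms involving only $U$ are handled by the transformation of Kodama \cite{Kodama}, whose nonlocal part we implement as a change of coordinates. For the other terms we trade $\pa_x V$ for $\eps^2 \pa_\tau V$ and introduce an antiderivative of $V$, as in \cite{BGSS}. Theorem \ref{main} then follows from Theorem \ref{stab} by variation of constants.

\subsection{Outline of the paper}

Section \ref{deux} contains the proofs of Lemma \ref{sup}, Proposition \ref{Laplace} and Theorem \ref{stab}. Propositions \ref{Bounded} and \ref{Normal} are proved in Sections \ref{trois} and \ref{quatre}. Theorem \ref{main} and Corollary \ref{bore} are derived in Section \ref{cinq}.

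\section{Bounds for the Korteweg-de Vries flow}
\label{deux}

We use the scattering theory of $-\pa_x^2 + q$, where $q = -U/6$ is a real Schwartz function (see \cite{DeTr}). Let ${\sf r}(k)$ be the reflection coefficient, $-k_i^2$ the eigenvalues and $d_i$ the norming constants, all relative to $+\infty$.

\subsection{Proof of Lemma \ref{sup}}

By density, we may take $U$ in the Schwartz class. The trace formulae of Zakharov and Faddeev \cite{ZaFa} state that $I_j$ is a positive multiple of
$$\frac{2 (-1)^j}{2j + 3} \sum_i k_i^{2j + 3} - \frac{1}{2\pi} \int_\R k^{2j + 2} \log(1 - |{\sf r}|^2)\, dk.$$
Since $m$ is even, $\sum k_i^{2m + 3} + \int k^{2m + 2} |{\sf r}|^2 \lesssim I_m$. Next, let $E_0 \leq 0$ be the bottom of the spectrum, and let $\pi \xi(x, E) \in [0, \pi]$ be the argument of the diagonal Green function at $E + i0$. By \cite{GeSi},
$$q(x) = E_0 + \lim_{\delta \to 0^+} \int_{E_0}^\infty e^{-\delta E} \big( 1 - 2 \xi(x, E) \big)\, dE.$$
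For $E = k^2$, $k > 0$, the Green function is $\frac{i}{2k} (|f|^2 + {\sf r} f^2)$, where $f$ is the Jost solution. Hence $|1 - 2\xi| \leq |{\sf r}|$, as observed in \cite{GHS}. For any $\kappa > 0$, the Cauchy-Schwarz inequality gives
$$|q(x)| \leq 2 |E_0| + 2 \int_0^\infty k |{\sf r}|\, dk \lesssim I_m^{2/(2m + 3)} + \kappa^2 + \kappa^{1/2 - m} I_m^{1/2}.$$
We conclude by taking $\kappa = I_m^{1/(2m + 3)}$. \qed

\medskip
We record two elementary facts. By the Gagliardo-Nirenberg inequalities, a monomial of degree $d$ in $I_j$ has an integral bounded by $K \| U \|_{L^\infty}^{d - 2} \| \pa_x^{j + 2 - d} U \|_{L^2}^2$. Interpolation then gives
\begin{equation}
\label{coer}
\| \pa_x^j U \|_{L^2}^2 \leq 2 I_j(U) + K \| U \|_{L^\infty}^j \| U \|_{L^2}^2.
\end{equation}
Moreover, expanding the polynomial $I_m$, we see that
\begin{equation}
\label{pert}
I_m(U + \varphi) \lesssim 1 \quad \text{if $U$ satisfies \eqref{class} and } \| \varphi \|_{H^m} \lesssim R^{-1}.
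\end{equation}

\subsection{Proof of Proposition \ref{Laplace}}

Say that a function $F$ on an interval is \emph{of positive type} if all the matrices $\big( F(\frac{c_i + c_j}{2}) \big)_{i, j}$ are positive semi-definite. This property is preserved by products, by integration against positive measures and by pointwise limits. By the Bernstein-Widder theorem \cite[Section 5.5]{Akh}, a continuous function of positive type on $\R$ is the Laplace transform of a positive measure. It is therefore enough to prove that our function is of positive type on any bounded interval, which we now fix.

Let $q = -(U + c\varphi)/6$. For $n$ large, let $\kappa_j = (n/12\tau)^{1/3} + j/n$, $1 \leq j \leq n$, so that $q + \kappa_j^2 \geq 1$. Let $f_j > 0$ solve $f_j'' = (q + \kappa_j^2) f_j$, with $f_j \to 0$ at $-\infty$ and $f_j \sim e^{\kappa_j x}$ at $+\infty$.

\setcounter{step}{0}
\begin{step}
\emph{The Wronskian $W_n(x)$ of $f_1, \dots, f_n$ is of positive type in $c$.}
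\end{step}

Let $B$ be the Brownian motion with generator $\pa_x^2$, and $T_y$ its hitting time of $y$. For $x \leq y$, the Feynman-Kac formula reads
$$\frac{f_j(x)}{f_j(y)} = \mathbb{E}_x \exp \Big( - \int_0^{T_y} (q + \kappa_j^2)(B_t)\, dt \Big).$$
The exponent is affine in $c$, so this ratio is of positive type. So is $f_j(x) = \lim_{y \to \infty} e^{\kappa_j y} f_j(x)/f_j(y)$.

For $x_1 < \dots < x_n$, consider $\det (f_j(x_i))_{i, j \leq n}$. We factor out $f_1(x_i)$ from each row, subtract consecutive rows, and use
$$\Big( \frac{f_j}{f_1} \Big)'(y) = \frac{\kappa_j^2 - \kappa_1^2}{f_1(y)^2} \int_{-\infty}^y f_1 f_j.$$
Subtracting consecutive rows once more, we find that this determinant equals
$$\prod_{j \geq 2} (\kappa_j^2 - \kappa_1^2)\ f_1(x_n) \iint \prod_{i < n} \Big( \frac{f_1(x_i)}{f_1(y_i)} \frac{f_1(z_i)}{f_1(y_i)} \Big) \det \big( f_{j + 1}(z_i) \big)_{i, j < n}\, dz\, dy.$$
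The domain is $x_i < y_i < x_{i + 1}$, $y_{i - 1} < z_i < y_i$, with $y_0 = -\infty$. All the ratios are of the kind just considered. By induction on its size, the determinant is of positive type. We conclude by dividing by $\prod_{i < j} (x_j - x_i)$ and letting all the $x_i$ tend to $x$.

\begin{step}
\emph{Passage to the limit.}
\end{step}

By the theorem of Crum \cite{Crum}, $q_n = q - 2 (\log W_n)''$ is obtained from $q$ by $n$ Darboux transformations. The $j$-th one acts on solutions by $\pa_x - (\log (W_j/W_{j - 1}))'$, with $W_0 = 1$. Here $W_j/W_{j - 1}$ is a positive solution at the energy $-\kappa_j^2$, below the spectrum, whose logarithmic derivative tends to $\kappa_j$ at both ends. The transformation thus preserves the spectrum and the Schwartz class. It multiplies ${\sf r}(k)$ by $\frac{\kappa_j - ik}{\kappa_j + ik}$, and $d_i$ by the value of this factor at $k = i k_i$. With $U_n = -6 q_n$, we have
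$$\theta[U_n](x) = \theta[U + c\varphi](x) + \log W_n(x) - \sum_j \kappa_j x - \sum_{i < j} \log(\kappa_j - \kappa_i),$$
since both sides have the same second derivative and vanish at $+\infty$. The first term on the right is affine in $c$. By Step 1, $\exp \theta[U_n](x)$ is of positive type.

The scattering data of $U_n(\cdot + \sum \kappa_j^{-1})$ are those of $U + c\varphi$ multiplied by
$$\prod_j e^{2ik/\kappa_j} \frac{\kappa_j - ik}{\kappa_j + ik} = \exp \Big( 2i \sum_j \int_0^k \frac{\xi^2\, d\xi}{\kappa_j (\kappa_j^2 + \xi^2)} \Big).$$
Since $\sum \kappa_j^{-3} \to 12 \tau$, this factor converges locally uniformly in $\mathbb{C}$ to $e^{8 i k^3 \tau}$, which is the factor produced by $S_\tau$. Each of its derivatives is polynomially bounded on $\R$, uniformly in $n$, and ${\sf r}$ is a Schwartz function. Hence the Marchenko kernels $F(y) = \frac{1}{2\pi} \int {\sf r}(k) e^{iky} dk + \sum d_i e^{-k_i y}$ converge, with uniform rapid decay as $y \to +\infty$. Finally, the formula of Dyson \cite{Dyson} states that $e^{\theta(x)}$ is the Fredholm determinant of the identity plus the operator with kernel $F(y + y')$ on $L^2(x, \infty)$. It follows that
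$$\theta[U_n] \Big( x + \sum \kappa_j^{-1} \Big) \to \theta[S_\tau(U + c\varphi)](x).$$
The exponential of the limit is of positive type. It is continuous in $c$, since $S_\tau$ is continuous on the Schwartz class. \qed

\subsection{Proof of Theorem \ref{stab}}

By symmetry and density, we may assume that $\tau > 0$ and $U, \varphi \in C_c^\infty(\R)$. We normalize $\| \varphi \|_{H^m} = R$, and set $M = R^2 (1 + \tau)$.

\setcounter{step}{0}
\begin{step}
\emph{Holomorphic extension.}
\end{step}

The Duhamel formula may be written as $S_\tau U = e^{-\tau \pa_x^3} U + 12\, \pa_x^2 \vartheta[U]$, where
$$\vartheta[U](x) = \frac{1}{24} \int_0^\tau \int_\R \mathcal{A} \Big( \frac{x - y}{(3(\tau - \sigma))^{1/3}} \Big) (S_\sigma U)^2(y)\, dy\, d\sigma, \qquad \mathcal{A}(z) = \int_z^\infty {\rm Ai}.$$
The function $\mathcal{A}$ is bounded and the $L^2$-norm is conserved, so that
\begin{equation}
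\label{vartheta}
\| \vartheta[U] \|_{L^\infty} \lesssim \tau \| U \|_{L^2}^2.
\end{equation}
Let $g(x, c) = \vartheta[U + c\varphi](x) - \vartheta[U](x)$. The function $\theta[S_\tau U] - \vartheta[U] = \theta[e^{-\tau \pa_x^3} U]$ is linear in $U$. By Proposition \ref{Laplace}, $e^{g(x, c)} = \int e^{c\xi} d\pi_x$ for some probability measure $\pi_x$. Taking $c = \pm 1$ and using \eqref{vartheta}, we get $\int e^{|\xi|} d\pi_x \leq e^{KM}$, with $K \geq 1$. For complex $c$ with $|c| \leq \delta \equiv (4KM)^{-1}$, the Jensen inequality gives
$$\Big| \int e^{c\xi} d\pi_x - 1 \Big| \leq \int e^{\delta |\xi|} d\pi_x - 1 \leq e^{1/4} - 1 < \frac12.$$
Hence $g(x, \cdot)$ extends holomorphically to the disc $|c| \leq \delta$, with $|g| \leq 1$, for every $x$.

\begin{step}
\emph{Interpolation with the conservation laws.}
\end{step}

Let $(P_j)_{j \geq 0}$ be a Littlewood-Paley decomposition and $g_j = K^{-1} 2^{-2j} P_j \pa_x^2 g$, where $K$ is such that $|g_j| \leq 1$ on the disc. Let $c$ be real with $|c| \leq \delta \leq R^{-2}$. By \eqref{pert}, Lemma \ref{sup} and \eqref{coer},
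\begin{equation}
\label{orbit}
\| S_\tau(U + c\varphi) \|_{L^\infty} \lesssim 1, \qquad \| S_\tau(U + c\varphi) \|_{H^m} \lesssim R.
\end{equation}
Thus $\| g_j(\cdot, c) \|_{L^2} \lesssim R\, 2^{-j(m + 2)}$ on the real diameter.

Let $2 < p \leq 3$, and let $c$ be non-real with $|c| \leq (p - 2) \delta/K$. Denote by $\omega$ the restriction to the diameter of the harmonic measure at $c$ of the half-disc containing $c$. For $K$ large, its mass $|\omega|$ is at least $2/p$. Since $\log |g_j|$ is subharmonic and non-positive,
$$|g_j(x, c)|^p \leq \exp \int \log |g_j(x, \cdot)|^2 \frac{d\omega}{|\omega|} \leq \int |g_j(x, \cdot)|^2 \frac{d\omega}{|\omega|}.$$
Integration in $x$ gives $\| g_j(\cdot, c) \|_{L^p} \lesssim (R\, 2^{-j(m + 2)})^{2/p}$.

Set $Z = dS_\tau(U) \varphi$ and $Z_1 = Z - e^{-\tau \pa_x^3} \varphi = 12\, \pa_c \pa_x^2 g(\cdot, 0)$. By the Cauchy formula, there exists $p_m > 2$ such that
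\begin{equation}
\label{LP}
\| P_j Z_1 \|_{L^\infty} \lesssim M 2^{2j}, \qquad \| P_j Z_1 \|_{L^p} \lesssim \frac{M R}{p - 2}\, 2^{-j(m - 1/2)} \quad (2 < p \leq p_m).
\end{equation}
For $p = p_m$, the Bernstein inequality gives $\| P_j Z_1 \|_{L^\infty} \lesssim M R\, 2^{-j(m - 1)}$. Summing the better of the two bounds, we obtain $\| Z \|_{L^\infty} \lesssim M R^{2/(m + 1)}$. This proves the first estimate.

For the second one, the equation $\pa_\tau Z + \pa_x^3 Z + \pa_x (Z S_\tau U) = 0$ gives $\pa_\tau \| Z \|_{L^2} \lesssim R \| Z \|_{L^\infty}$. Hence $\| Z \|_{L^2}$ is bounded by a fixed power of $M$. The kernel of $P_j \pa_x e^{-\tau \pa_x^3}$ has $L^1$-norm at most $K (1 + \tau) 2^{4j}$, so that the Duhamel formula yields $\| P_j Z_1 \|_{L^1} \lesssim M^K 2^{4j}$. We interpolate this bound with \eqref{LP}. The exponent of the $L^1$-norm is at most $p - 2$. Choosing for $p - 2$ a small multiple of $1/\log(1 + M)$, we get $\| P_j Z_1 \|_{L^2} \lesssim 2^{-j} M R \log(1 + M)$, and it remains to sum over $j$. \qed

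\begin{remark}
\label{weak}
By Proposition \ref{Laplace}, $U \mapsto \vartheta[U](x)$ is convex. By \eqref{vartheta}, it is then Lipschitz on balls of $L^2(\R)$, uniformly in $x$. By scaling, this holds for \eqref{KdVl} with constants independent of $\ell$. Weak limits as $\ell \to \infty$ are therefore unchanged when the datum is replaced by a family converging to it in $L^2(\R)$, as is done in \cite{LaLe}.
\end{remark}

\section{Bounds for the rescaled functions}
\label{trois}

In this section, we prove Proposition \ref{Bounded}. We work in the original variables, and write $x$ for $\x$, $\pa$ for $\pa_x$, $u$ for $(u_+, u_-)$, and $\| \cdot \|$ for the $L^2$-norm on $\R$ or on $\Sigma = \R \times (-1, 0)$.

\subsection{Long-wave expansions}

We map $\Sigma$ onto the fluid domain by $y = z + \sigma$, where $\sigma = (1 + z) \eta$, and set $h = 1 + \eta$. The physical derivatives become the commuting operators
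$$D_i = \pa_i - \beta_i \pa_z, \qquad \beta_i = h^{-1} \pa_i \sigma, \qquad i \in \{ t, x, z \}.$$
Let $D = (D_x, D_z)$, let $w = (w_1, w_2) = D\Phi$ be the velocity, and let $p$ be the sum of the pressure and of $y$. With ${\bf n} = (-\pa \eta, 1)$, system \eqref{WW} gives
\begin{equation}
\label{Euler}
\begin{gathered}
(D_t + w \cdot D) w + Dp = 0, \quad D \cdot w = 0 \quad \text{in } \Sigma,\\
p = \eta, \quad \pa_t \eta = w \cdot {\bf n} \quad \text{at } z = 0, \qquad w_2 = 0 \quad \text{at } z = -1,
\end{gathered}
\end{equation}
as well as
\begin{equation}
\label{cons}
\pa_t \eta + \pa \Big( h \int_{-1}^0 w_1\, dz \Big) = 0, \qquad \pa_t v + \pa \Big( \eta + v w_1 - \frac12 |w|^2 \Big) \Big|_{z = 0} = 0.
\end{equation}
The function $W = w_1 - i w_2$ is holomorphic in $x + iy$, which means that
\begin{equation}
\label{CR}
D_z W = i D_x W = \frac{i\, \pa W}{1 + i \pa \sigma}.
\end{equation}
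We have $h\, D \cdot D = {\rm div} (I + \mathbb{P}) \nabla$, where the matrix $\mathbb{P}$ is a smooth function of $(z, \eta, \pa \eta)$ which vanishes with $(\eta, \pa \eta)$. Hence, for any $\chi$ vanishing at $z = 0$,
\begin{equation}
\label{var}
\int_\Sigma \nabla (\Phi - \psi) \cdot \nabla \chi = - \int_\Sigma \big( (v, 0) + \mathbb{P} \nabla \Phi \big) \cdot \nabla \chi.
\end{equation}
For $k \geq 1$, $\| f \|_{k, \nu} = \sum_{j \leq k} \nu^{1/2 - j} \| \pa^j f \|$ is an algebra norm on functions of $x$, uniformly in $\nu > 0$. Differentiating \eqref{var} and testing with $\pa^j (\Phi - \psi)$, we get
\begin{equation}
\label{ell}
\| w \|_{k, \nu} \lesssim \| v \|_{k, \nu} \quad \text{when } \| (\eta, \pa \eta) \|_{k, \nu} \text{ is small.}
\end{equation}

In the next lemma, $f = \boO(\delta)$ means that $\sup_z \| \pa_x^i \pa_t^j f \|_{L^2(\R)} \lesssim \delta \nu^{i + j - 1/2}$ for $i + j \leq k$. The lemma is classical (see \cite[Chapter 3]{Lannes}), and we recall its proof.

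\begin{lemma}
\label{Exp}
Let $J \geq 2$ and $k \geq 1$. Assume that $\nu^2 \leq \alpha \leq \nu$ and $\| u \|_{k', \nu} \lesssim \alpha$, where $k'$ is large enough in terms of $J$ and $k$, and $\nu$ is small enough. Then
\begin{gather}
\label{exp1}
w_1 = v + \boO(\alpha^2), \qquad w_2 = -(1 + z) \pa v + \boO(\alpha^2 \nu), \qquad \pa_z p = \boO(\alpha \nu^2),\\
\label{exp2}
\pa_t u_\pm \pm \pa \Big( \sum_{j = 1}^J F_{2j}^\pm + \boO(\alpha^{J + 1}) \Big) = 0.
\end{gather}
Here $F_{2j}^\pm$ is a universal polynomial of weight $2j$ in $u$ and its derivatives, $F_2^\pm = u_\pm$, and
$$6 F_4^\pm = \pa^2 u_\pm + \frac12 u_\pm^2 - \frac13 u_\pm u_\mp - \frac16 u_\mp^2 - \pa^2 u_\mp.$$
\end{lemma}

\begin{proof}
Each step below costs finitely many derivatives. By \eqref{ell}, \eqref{CR} and the trace inequality, $w = \boO(\alpha)$ as far as $x$-derivatives are concerned. By \eqref{cons}, $\pa_t u$ obeys the same bounds as $\pa u$. Differentiating \eqref{var} in time and iterating, we obtain $u, w = \boO(\alpha)$. By \eqref{CR}, $D_x^j W = \boO(\alpha \nu^j)$. Let $b = W|_{z = -1}$, which is real. The Taylor formula in $y$ gives
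$$W = \sum_{j \leq 2J} \frac{(i h (1 + z))^j}{j!} \pa^j b + \boO(\alpha \nu^{2J + 1}).$$
A monomial of weight $2j$ in $(\eta, b)$ is $\boO(\alpha^j)$. Hence $v = (w_1 + w_2 \pa \eta)|_{z = 0}$ equals $b - \frac12 \pa^2 b$, plus polynomials of even weight at least $6$, plus $\boO(\alpha^{J + 1})$. We invert this relation by iteration and insert the result in \eqref{cons}. The two fluxes are $v + \eta v + \frac13 \pa^2 v$ and $\eta + \frac12 v^2$, up to terms of weight at least $6$. This gives \eqref{exp2} and the expansions of $w$. The bound on $\pa_z p$ follows from $D_z p = -(D_t + w \cdot D) w_2$.
\end{proof}

\subsection{Setting of the continuity argument}

Set $\lambda = \eps^{\gamma/15}$ and $\alpha = R \eps^2$. By \eqref{T}, $\eps^2 \leq \alpha \leq \eps$. We choose successively an integer $n$, large in terms of $l$, $m$ and $\gamma$, an integer $J$ such that $\lambda^{2J} \leq \eps^{2n + 8}$, and an integer $N$, large in terms of $J$. For real $j \geq 0$, let
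$$\rho_j = \alpha\, \eps^{\min(j, n) - 1/2} \lambda^{\max(j - n, 0)}.$$
We assume that on some interval $[0, t_1]$, with $t_1 \leq 6 T \eps^{-3}$,
\begin{gather}
\label{B1}
\| u \|_{L^\infty} \leq A \eps^2, \qquad \| u \| \leq A R \eps^{3/2}, \qquad \| \pa^n u \| \leq A \eps^{n + 3/2},\\
\label{B2}
\| \pa^N \eta \| + \| \pa^N w \| \leq \rho_N.
\end{gather}
The constant $A$ will be fixed at the end. Implicit constants may depend on $A$, and $\eps$ is small in terms of $A$. By \eqref{T},
\begin{equation}
\label{t1}
\eps \alpha^2 t_1 = \ell \eps^5 t_1 \leq 6 \lambda^{15}.
\end{equation}
By interpolation, $\| \pa^j u \| \lesssim \rho_j$ for $j \leq n$. Lemma \ref{Exp} therefore applies with $\nu = \eps$, for a number of terms and of derivatives fixed before $n$.

\subsection{Bounds for the highest derivatives}

\begin{lemma}
\label{High}
Under assumptions \eqref{B1} and \eqref{B2}, we have $\| \pa^N \eta \| + \| \pa^N w \| \lesssim \lambda^{1/2} \rho_N$ on $[0, t_1]$.
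\end{lemma}

\setcounter{step}{0}
\begin{step}
\emph{Let $\zeta = \pa^N \eta$, and let $\boP$ be the multiplier $\cosh((1 + z)\xi)/\cosh \xi$. For $j \leq N - 1$,}
\begin{equation}
\label{bounds}
\sup_z \| \pa^j (\eta, \pa \eta, v, w, \beta_i) \|_{L^2(\R)} \lesssim \rho_j, \quad \| \pa^j (\nabla w, Dw, \nabla p) \| \lesssim \rho_{j + 1}, \quad \| \pa^N p - \boP \zeta \| \lesssim \alpha \rho_N.
\end{equation}
\end{step}

The function $j \mapsto \rho_j$ is decreasing and log-convex, and $\rho_{1/2} = \alpha$. Hence $\rho_{i + 1/2} \rho_j \leq \alpha \rho_{i + j}$ for integers $i \leq j$. In all products, we place the factor with fewer derivatives in $L^\infty_x$, using $\| f \|_{L^\infty}^2 \leq \| f \| \| \pa f \|$, and we apply this inequality.

Interpolation gives $\| \pa^j \eta \| \lesssim \rho_j$ for $j \leq N$. The same bound holds for $w$, by \eqref{ell} for $j \leq n$ and then by interpolation. Identity \eqref{CR} gives the bounds on $\nabla w$ and $Dw$. The trace inequality and $\pa_t \eta = w \cdot {\bf n}$ then give the first group of bounds. The function $p' = p - \boP \eta$ vanishes at $z = 0$, satisfies the Neumann condition at $z = -1$, and solves
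$$\Delta p' = - {\rm div}(\mathbb{P} \nabla p) - h\, {\rm tr} \big( (Dw)^2 \big).$$
Let $\Pi = \max_{j < N} \rho_{j + 1}^{-1} \| \pa^j \nabla p \|$. Testing with $\pa^j p'$ and using the Poincar\'e inequality, we find that $\| \pa^j \nabla p' \| \lesssim \alpha (1 + \Pi) \rho_{j + 1}$. Since $\| \pa^j \nabla \boP \eta \| \lesssim \| \pa^{j + 1} \eta \|$, we get $\Pi \lesssim 1$, and \eqref{bounds} follows.

\begin{step}
\emph{The local energy identity.}
\end{step}

For a function $f$ on $\Sigma$, let $f^\sharp = \pa^N f - \pa^N \sigma\, D_z f$. The Leibniz formula, applied to $\beta_i \pa_z f$ and to $h \beta_i = \pa_i \sigma$, gives
$$\pa^N D_i f = D_i f^\sharp + \pa^N \sigma\, D_z D_i f - C_i(f), \qquad C_i(f) = \sum_{j = 1}^{N - 1} \binom{N}{j} \pa^j \beta_i \big( \pa^{N - j} \pa_z f - \pa^{N - j} \eta\, D_z f \big).$$
Write $C = (C_x, C_z)$ and $\mathfrak{a} = 1 - D_z p|_{z = 0}$. Applying $\pa^N$ to \eqref{Euler}, we obtain
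\begin{gather*}
(D_t + w \cdot D) w^\sharp + D p^\sharp = H_1, \quad D \cdot w^\sharp = H_2 \quad \text{in } \Sigma,\\
p^\sharp = \mathfrak{a} \zeta, \quad \pa_t \zeta + w_1 \pa \zeta - w^\sharp \cdot {\bf n} = H_3 \quad \text{at } z = 0, \qquad w_2^\sharp = 0 \quad \text{at } z = -1,
\end{gather*}
where $H_2 = C_x(w_1) + C_z(w_2)$ and
\begin{align*}
H_1 & = \pa^N \sigma\, (D_z w \cdot D) w - \sum_{j = 1}^N \binom{N}{j} \pa^j w \cdot \pa^{N - j} Dw + C_t(w) + w \cdot C(w) + C(p),\\
H_3 & = \zeta\, D_z w \cdot {\bf n} - \sum_{j = 1}^{N - 1} \binom{N}{j} \pa^j w_1\, \pa^{N - j} \pa \eta.
\end{align*}
Therefore the density and the flux
$$\mathfrak{e} = \frac12 \int_{-1}^0 |w^\sharp|^2 h\, dz + \frac12 \mathfrak{a} \zeta^2, \qquad \mathfrak{f} = \int_{-1}^0 \Big( p^\sharp w_1^\sharp + \frac12 w_1 |w^\sharp|^2 \Big) h\, dz + \frac12 \mathfrak{a} w_1 \zeta^2$$
satisfy
\begin{equation}
\label{local}
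\pa_t \mathfrak{e} + \pa \mathfrak{f} = \int_{-1}^0 (w^\sharp \cdot H_1 + p^\sharp H_2) h\, dz + \mathfrak{a} \zeta H_3 + \frac12 \big( \pa_t \mathfrak{a} + \pa(\mathfrak{a} w_1) \big) \zeta^2.
\end{equation}
Outside the integrals, $w_1$ stands for its value at $z = 0$.

\begin{step}
\emph{Let $\kappa(x) = \eps/\cosh(\eps x)$ and $\varrho = \kappa * (\eta^2 + v^2)$. The functions $H_1$, $H_2$, $H_3$ and $(\pa_t \mathfrak{a} + \pa(\mathfrak{a} w_1)) \zeta$ are bounded pointwise by}
\begin{equation}
\label{source}
\eps (\varrho^{1/2} + \alpha^2) H, \quad \text{\emph{for some function $H$ with}} \ \| H \| \lesssim \lambda^{-5} \rho_N.
\end{equation}
\end{step}

Interpolation on the interval of centre $x$ and length $\eps^{-1}$ gives
$$|\pa u| + |\pa^2 u| \lesssim \eps \big( \lambda^{-3} \varrho^{1/2} + \lambda^{n - 3} \alpha \big) \leq \eps \big( \lambda^{-3} \varrho^{1/2} + \alpha^2 \big).$$
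Let $f$ be in one of the lists $(\eta, \pa \eta, w, \beta_i)$ and $(\pa_z w, Dw, \pa_z p)$. By Lemma \ref{Exp} and \eqref{CR}, $f$ is a linear combination of $u$ and $\pa u$, with bounded coefficients depending on $z$, up to $\boO(\alpha^2)$. Since $\eps^2 \leq \alpha$, the previous bound holds for $|\pa f|$ and $|\pa^2 f|$. It also holds for $|Dw| \lesssim |\pa w|$, and for $\pa_t \mathfrak{a} + \pa(\mathfrak{a} w_1)$.

This settles the terms in which one of the last two functions multiplies $\zeta$ or $\pa^N w$. Up to bounded factors, all the other terms have the form $\pa^j f\, \pa^{N - j} f'$ with $1 \leq j \leq N/2$, where $f$ and $f'$ belong to our lists, and at most one of them to the second list. For $j \leq 2$, we use the pointwise bound and $\| \pa^{N - j} f' \| \lesssim \lambda^{-2} \rho_N$. For $j \geq 3$, \eqref{bounds} and log-convexity bound the $L^2$-norm of the product by
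$$\rho_{j + 1/2}\, \rho_{N - j} \leq \rho_{7/2}\, \rho_{N - 3} \leq \eps \alpha^2 \lambda^{-3} \rho_N.$$

\begin{step}
\emph{The weight.}
\end{step}

Define
$$g(x, t) = \frac{2 \eps}{\alpha^2} \int_{-\infty}^x \kappa * (\eta v).$$
Then $|g| \lesssim 1$ and $|\pa g| \leq \eps \alpha^{-2} \varrho$. By Lemma \ref{Exp},
$$2 \pa_t (\eta v) + \pa \Big( \eta^2 + v^2 + 2 \eta v^2 + v \pa^2 v - \frac16 \pa^2 (v^2) \Big)$$
has $L^1$-norm at most $K \alpha^4$. Since $|\pa^j \kappa| \lesssim \eps^j \kappa$ and $\varrho \lesssim \alpha^2$, it follows that
\begin{equation}
\label{gt}
\big| \pa_t g + \eps \alpha^{-2} \varrho \big| \lesssim \eps (\varrho^{1/2} + \alpha^2).
\end{equation}
Let $b = (e^g \varrho)^{1/2}$, so that $b \lesssim \alpha$ and $|\pa^j b| \lesssim \eps^j b$. We claim that, for some $c > 0$,
\begin{equation}
\label{slow}
\| b p^\sharp \| \leq (1 - c \lambda^4) \| b \zeta \| + K \alpha^2 \rho_N.
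\end{equation}
This inequality expresses that short waves are slower than long ones. By \eqref{bounds}, we may replace $p^\sharp$ by $\boP \zeta$. The kernel $k_z$ of $\boP$ is positive, and $\int k_z(x) \cosh x\, dx = \cos(1 + z)/\cos 1$. Since $|b(x) - b(x')| \lesssim \eps e^{|x - x'|} b(x')$, we get $\| b \boP \zeta - \boP(b \zeta) \| \lesssim \eps \| b \zeta \|$, and $\eps \ll \lambda^4$. Next,
$$\int_{-1}^0 \frac{\cosh^2((1 + z)\xi)}{\cosh^2 \xi}\, dz \leq 1 - c \min(\xi^2, 1).$$
It remains to bound the part of $b \zeta$ with frequencies $|\xi| \leq \lambda^2$. We write
$$b \zeta = \sum_j (-1)^j \binom{N - n}{j} \pa^{N - n - j} (\pa^j b\, \pa^n \eta).$$
This part thus has norm at most $K \lambda^{2(N - n)} \alpha \rho_n = K \lambda^{N - n} \alpha \rho_N \leq K \alpha^2 \rho_N$, which proves \eqref{slow}.

\begin{proof}[End of the proof of Lemma \ref{High}]
Let $E = \int e^g \mathfrak{e}$ and $Y^2 = \int b^2 \mathfrak{e}$. The functions $h - 1$, $\mathfrak{a} - 1$ and $w_1$ are bounded by $K\alpha$, and $\alpha \ll \lambda^4$. By \eqref{slow} and the Cauchy-Schwarz inequality, with a smaller $c$,
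$$\int b^2 |\mathfrak{f}| \leq (1 - c \lambda^4) Y^2 + K \alpha^2 \rho_N Y.$$
The derivative of $E$ is the sum of $\int e^g (\mathfrak{e}\, \pa_t g + \mathfrak{f}\, \pa g)$ and of the integral against $e^g$ of the right-hand side of \eqref{local}. By \eqref{source}, \eqref{gt} and \eqref{slow},
$$\frac{dE}{dt} \leq - c \lambda^4 \frac{\eps}{\alpha^2} Y^2 + K \eps \lambda^{-5} \rho_N \big( Y + \alpha^2 \rho_N \big) \leq K' \eps \alpha^2 \lambda^{-14} \rho_N^2.$$
By \eqref{data} and \eqref{ell}, $E(0) \lesssim \alpha^2 \eps^{2N - 1} \leq \lambda \rho_N^2$. In view of \eqref{t1}, $E \lesssim \lambda \rho_N^2$ on $[0, t_1]$. Since $E$ is equivalent to $\| \pa^N \eta \|^2 + \| \pa^N w \|^2$, the lemma follows.
\end{proof}

\subsection{Almost conserved quantities}

\begin{lemma}
\label{Low}
Under assumptions \eqref{B1} and \eqref{B2}, the variation of $I_j(U) + I_j(V)$ on $[0, t_1]$ is at most $K \eps^\gamma$ for $j = m$, and at most $K \lambda^{1/2}$ for $j = n$.
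\end{lemma}

\begin{proof}
For polynomials in $u$ and its derivatives, we write $\equiv$ for equality up to an $x$-derivative.

\emph{Size of monomials.} By \eqref{B1}, \eqref{bounds} and interpolation, since $N$ is large,
\begin{gather*}
\| \pa^j u \|_{L^\infty} \lesssim \eps^{j + 2}, \quad \| \pa^j u \| \lesssim R \eps^{j + 3/2} \quad (j < n),\\
\| \pa^j u \|_{L^2 \cap L^\infty} \lesssim \eps^{n + 3/2} \lambda^{(j - n)/2} \quad (n \leq j \leq N - 2).
\end{gather*}
Integrating by parts the highest derivative, we reduce any monomial of degree at least two to monomials $P\, \pa^i u\, \pa^j u$, where $j \leq i \leq j + 1$ and $P$ contains derivatives of order at most $j$. Let ${\sf w}$ be the weight. The integral of a reduced monomial is at most $K \ell \eps^{{\sf w} - 1}$ if $j < n$, and at most $K \| P \|_{L^\infty} \lambda^{(i - n)/2} \eps^{2n + 3}$ if $j \geq n$.

Call a monomial \emph{good} if, after removing two factors of highest order, the rest has weight at least $5$. The reduction preserves this property. Since $\ell \eps^2 \leq \eps^\gamma$, the integral of a monomial is bounded by a constant times
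\begin{equation}
\label{sizes}
\begin{aligned}
& \eps^\gamma \eps^{2m + 3} && \text{if } {\sf w} \geq 2m + 6, && \ell \eps^{2m + 8} && \text{if } {\sf w} \geq 2m + 9,\\
& \lambda^{1/2} \eps^{2n + 3} && \text{if } {\sf w} \geq 2n + 6, \qquad && \ell \eps^{2n + 8} && \text{if } {\sf w} \geq 2n + 9 \text{ and it is good.}
\end{aligned}
\end{equation}

Let $\boD = \boD_1 + \boD_3 + \dots + \boD_{2J - 1}$, where $\boD_{2j - 1}$ is the derivation commuting with $\pa$ such that $\boD_{2j - 1} u_\pm = \mp \pa F_{2j}^\pm$. It raises the weight by $2j - 1$. Since $\rho_j \leq \lambda^{j + 3/2}$, \eqref{bounds} allows us to apply Lemma \ref{Exp} with $(\lambda^2, \lambda)$ in place of $(\alpha, \nu)$, and $k' = N - 1$. Hence, if $e$ is a fixed polynomial with terms of degree at least two and weight at most $2J$, then $\frac{d}{dt} \int e$ differs from $\int \boD e$ by at most $K \lambda^{2J} \leq K \eps^{2n + 8}$. The terms of $\boD e$ of weight greater than $2J + 1$ satisfy the same bound.

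\emph{First correction.} For $j \in \{ m, n \}$, we start from the density of $I_j(u_+) + I_j(u_-)$. Its image by $\boD_1$ is a derivative. Let $\nabla I_j$ be the $L^2$-gradient of $I_j$. Since $I_j$ is conserved by \eqref{KdV}, the image by $\boD_3$ is equivalent to
$$\frac16 \nabla I_j(u_+)\, \pa \Big( \frac13 u_+ u_- + \frac16 u_-^2 + \pa^2 u_- \Big)$$
minus the symmetric expression. By translation invariance, $u_+ \pa \nabla I_j(u_+)$ is a derivative. Each term is thus equivalent to one of the form $P_+(u_+)\, \pa P_-(u_-)$, and
\begin{equation}
\label{cross}
2 P_+(u_+)\, \pa P_-(u_-) \equiv \boD_1 \big( P_+(u_+) P_-(u_-) \big).
\end{equation}
Adding terms of weight $2j + 6$, we obtain a density $e_j$ such that $\boD e_j$ is equivalent to terms of odd weight at least $2j + 9$. For $j = m$, the lemma follows from \eqref{sizes} and \eqref{t1}, since $I_j(u_+) = \eps^{2j + 3} I_j(U)$, and similarly for $V$.

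\emph{Further corrections for $j = n$.} We remove the terms of $\boD e_n$ which are not good, successively for ${\sf w} = 2n + 9, 2n + 11, \dots, 2J + 1$. Consider such a reduced monomial. The weight of $P$ is at most $4$, so that the two other factors have order at least $n$. If they belong to the same wave, then by parity and one integration by parts, we are left with good terms and with terms of the first two kinds below. Otherwise, the monomial is of the third kind:
$${\rm (i)} \ \pa u_\pm (\pa^k u_\pm)^2, \qquad {\rm (ii)} \ \pa u_\mp (\pa^k u_\pm)^2, \qquad {\rm (iii)} \ P\, \pa^i u_+ \pa^k u_-.$$
We first remove (i). The density $u_\pm (\pa^{k - 1} u_\pm)^2$ has weight ${\sf w} - 3$, and its image by $\boD_1$ is a derivative. Its image by $\boD_3$ is equivalent to $\mp \frac12 \pa u_\pm (\pa^k u_\pm)^2$, plus terms which are quartic or contain both waves. These do not produce (i) again. We next remove (ii) by \eqref{cross}. For (iii), we use
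$$2 P\, \pa^i u_+ \pa^k u_- \equiv \boD_1 \big( P\, \pa^i u_+ \pa^{k - 1} u_- \big) - \big( (\boD_1 + \pa) P \big)\, \pa^i u_+ \pa^{k - 1} u_-.$$
After at most three iterations, the last term is zero or good. The corrections for (ii) and (iii) have weight ${\sf w} - 1$, so that $\boD - \boD_1$ sends them to higher weights.

All the corrections have even weight, at least $2n + 6$. By \eqref{sizes}, they contribute at most $K \lambda^{1/2} \eps^{2n + 3}$, while the corrected quantity has a time derivative bounded by $K \ell \eps^{2n + 8}$. We conclude by \eqref{t1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Bounded}]
Here $K$ denotes constants independent of $A$. By Lemma \ref{Exp}, the energy equals $\| \eta \|^2 + \| v \|^2$ up to $o(R^2 \eps^3)$. Its conservation gives $\| (U, V) \|_{L^2} \leq K R$. By \eqref{data}, Lemma \ref{Low} and $\ell \leq \eps^{-2}$,
$$I_m(U) + I_m(V) \leq K \ell^{-1} + \eps^{\gamma/2} \leq K \ell^{-\gamma/4}, \qquad I_n(U) + I_n(V) \leq K.$$
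Lemma \ref{sup} gives $\| (U, V) \|_{L^\infty} \leq K \ell^{-\gamma/(4m + 6)}$. For $n \geq (4m + 6)/\gamma$, inequality \eqref{coer} then yields $\| \pa^n (U, V) \|_{L^2} \leq K$. If $A$ is large enough, \eqref{B1} thus holds with $A/2$ in place of $A$. By Lemma \ref{High}, \eqref{B2} holds with $\rho_N/2$. Both improved bounds hold at $t = 0$, by \eqref{data} and \eqref{ell}. Moreover, $\| u \|_{H^{s_0}} \lesssim \rho_0 \leq \eps^{1/2}$. By Proposition \ref{Cauchy} and continuity, the solution exists and satisfies \eqref{B1} for $\tau \leq T$. Since $n > l$, the proposition follows by interpolation.
\end{proof}

\section{Estimates for the interaction terms}
\label{quatre}

In this section, we prove Proposition \ref{Normal}. We return to the rescaled variables and set $\mu = \eps^2/12$. We write $O(\delta)$ for a function whose $W^{l, \infty}$-norm is at most $K \delta$, and whose $H^l$-norm is at most $K \delta R$. By Proposition \ref{Bounded}, the integer $l$ may be taken as large as we need. Lemma \ref{Exp} with $J = 7$ gives
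\begin{equation}
\label{UV}
\pa_\tau U = \pa_x f, \qquad \pa_\tau V = \mu^{-1} \pa_x V + \pa_x g.
\end{equation}
Here $f = f_4 + \mu f_6 + O(\mu^2)$ and $g = g_4 + O(\mu)$, where $f_4$, $f_6$ and $g_4$ are polynomials of the indicated weights, and
$$f_4 = - \pa_x^2 U - \frac12 U^2 + \frac13 U V + \frac16 V^2 + \pa_x^2 V.$$
Let $\Theta$ and $\Upsilon$ vanish at $(0, 0)$ and satisfy $(\pa_x, \pa_\tau) \Theta = (U, f)$ and $(\pa_x, \pa_\tau) \Upsilon = (V, \mu^{-1} V + g)$. Integrating along characteristics and using \eqref{data}, we obtain
\begin{equation}
\label{prim}
|\Theta| + |\Upsilon| \lesssim \ell + \tau \lesssim \mu^{-1}, \qquad |\Upsilon(x, \tau)| \leq K \ell + \Gamma(x + \tau/\mu),
\end{equation}
where $\Gamma(\xi) = \int_0^T |g(\xi - \sigma/\mu, \sigma)|\, d\sigma$. In particular, $\| \Gamma \|_{L^2} \lesssim R T$.

\setcounter{step}{0}
\begin{step}
\emph{Change of coordinates and of unknown.}
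\end{step}

For constants $c_0$, $c_1$, $c_2$ to be chosen, let
$$X = x + \mu \Big( c_0 \Theta + \frac13 \Upsilon \Big).$$
Then $\pa_x X = 1 + \mu (c_0 U + \frac13 V)$, so that $x \mapsto X$ is a diffeomorphism, and $\pa_\tau X = \frac13 V + \mu (c_0 f + \frac13 g)$. Let $\tilde U$ and $\tilde V$ denote $U$ and $V$ as functions of $(X, \tau)$, and let primes denote $X$-derivatives. By \eqref{UV},
\begin{align*}
\pa_\tau \tilde U & = \boK(\tilde U) + \frac13 \tilde U \tilde V' + \Big( \frac16 \tilde V^2 + \tilde V'' \Big)' + \mu P_7 + O(\mu^2),\\
\pa_\tau \tilde V & = \mu^{-1} \tilde V' + P_5 + O(\mu),
\end{align*}
with polynomials $P_5$ and $P_7$ of weights $5$ and $7$. Hence the function
$$Z = \tilde U - \mu \Big( \frac13 \tilde U \tilde V + \frac16 \tilde V^2 + \tilde V'' \Big) + \mu \big( c_1 \tilde U'' + c_2 \tilde U^2 \big)$$
satisfies
\begin{equation}
\label{Z}
\pa_\tau Z = \boK(Z) + \mu P(Z, \tilde V) + O(\mu^2),
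\end{equation}
where $P$ has weight $7$. A direct computation gives
$$P(Z, 0) = P^0(Z) - c_0 \Big( 3 Z Z''' + 3 Z' Z'' + \frac12 Z^2 Z' \Big) - 2 c_1 Z' Z'' + c_2 \big( 6 Z' Z'' + Z^2 Z' \big),$$
where $P^0$ does not depend on the $c_i$. The polynomials of weight $7$ in $Z$ are spanned by $Z^{(5)}$, $Z Z'''$, $Z' Z''$ and $Z^2 Z'$. The coefficients of $c_0$, $c_1$, $c_2$ and the polynomial $\boK_5$ form a basis of this space. We may therefore fix universal constants $c_i$ such that $\mu P(Z, 0) = c_5 \eps^2 \boK_5(Z)$.

\begin{step}
\emph{Removal of the mixed terms.}
\end{step}

The rest of $P$ is a sum of terms $\Pi_M(Z) M(\tilde V)$, where $M$ is a non-constant monomial of weight $2$, $3$, $4$, $5$ or $7$. By inspection, each such $M$ is the derivative of a polynomial $\Upsilon_M$, except $\tilde V$ and $\tilde V^2$. For these two, we take $\Upsilon_M = \Upsilon$ and $\Upsilon_M = \int_{-\infty}^X \tilde V^2$ respectively, and we note that $\Pi_M$ has no constant term. In the polynomial cases, $\mu \pa_\tau \Upsilon_M - M = O(\mu)$. In the two other cases, this difference is at most $K \mu \ell$ in $W^{l, \infty}$. All the $\Upsilon_M$ have bounded $X$-derivatives and, except $\Upsilon$, they are bounded by $K \ell$. We set
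$$Q = Z - \mu^2 \sum_M \Pi_M(Z) \Upsilon_M.$$
By \eqref{prim}, $Q = \tilde U + O(\mu)$. Since $I_m(\tilde U) \leq I_m(U) + K \mu \ell$, inequality \eqref{pert} shows that $Q$ satisfies \eqref{class}. Since $|X - x| \lesssim \mu (\ell + \tau)$, the mean value formula gives \eqref{N2}. At $\tau = 0$, it also gives, by \eqref{data},
$$\| Q(0) - U^0 \|_{H^m} \lesssim \mu R + \mu \ell \| \pa_x U^0 \|_{H^m} \lesssim \mu R.$$
The mixed terms of order $\mu$ cancel in the equation for $Q$. Using $\pa_\tau Z = \boK(Z) + O(\mu)$ and $\mu |\Upsilon| \lesssim 1$, we are left with
\begin{equation}
\label{r}
\| r \|_{H^m} \lesssim \mu^2 \Big( \ell R + \sum_{j \leq m + 6} \| \Upsilon\, \pa_X^j Z \|_{L^2} \Big).
\end{equation}

\begin{step}
\emph{For $j \leq m + 6$ and $\xi \in \R$, along the line $x = \xi - \tau/\mu$, we have}
\begin{equation}
\label{trans}
\int_0^T |\pa_X^j Z|^2\, d\tau \lesssim \mu^{1 - \gamma} \ell.
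\end{equation}
\end{step}

Let $\chi = \tanh(x + \tau/\mu - \xi)$ and $\chi_1 = 1 - \chi^2$. At fixed $X$, we have $\pa_\tau \chi \geq (\mu^{-1} - K) \chi_1$, and $|\chi'| + |\chi''| \lesssim \chi_1$. Moreover,
$$2 Z \boK(Z) = (Z Z')'' - \Big( 3 Z Z'' + \frac23 Z^3 \Big)'.$$
By \eqref{Z} and integration by parts,
$$\frac{d}{d\tau} \int \chi Z^2\, dX \geq \frac{1}{\mu} \int \chi_1 Z^2\, dX - K \int \chi_1 |Z|\, dX - K \mu \ell \geq \frac{1}{2\mu} \int \chi_1 Z^2\, dX - K' \mu \ell.$$
Hence $\int_0^T \int \chi_1 Z^2 \lesssim \mu \ell$. If $l$ is large enough, interpolation on a unit interval gives $|\pa_X^j Z|^2 \lesssim \mu^{-\gamma} \int \chi_1 Z^2\, dX + \mu^2$ at the point $x = \xi - \tau/\mu$. This proves \eqref{trans}.

\begin{proof}[End of the proof of Proposition \ref{Normal}]
By \eqref{prim}, \eqref{trans}, the Cauchy-Schwarz inequality and the Fubini theorem,
$$\int_0^T \| \Upsilon\, \pa_X^j Z \|_{L^2}\, d\tau \lesssim \ell R T + T^{1/2} \| \Gamma \|_{L^2} (\mu^{1 - \gamma} \ell)^{1/2} \lesssim \frac{R}{\mu} \Big( \mu \ell T + (\mu \ell T)^{3/2} \mu^{-\gamma/2} \Big).$$
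By \eqref{T}, $\mu \ell T \lesssim \mu^{\gamma/2}$, so that the right-hand side is at most $K R/\mu$. Together with \eqref{r}, this proves \eqref{N1}.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{cinq}

We fix $N$ so that Proposition \ref{Normal} applies. Differentiating $\sigma \mapsto S_{\tau - \sigma} Q(\sigma)$, and using the commutation of $\boK$ and $\boK_5$, we obtain
$$Q(\tau) - S_\tau U^0 = \big( S_\tau Q(0) - S_\tau U^0 \big) + \int_0^\tau dS_{\tau - \sigma}(Q(\sigma))\, r(\sigma)\, d\sigma + c_5 \eps^2 \int_0^\tau \boK_5 \big( S_{\tau - \sigma} Q(\sigma) \big)\, d\sigma.$$
Since $\eps^2 R \leq R^{-1}$, \eqref{N1} and \eqref{pert} show that the segment from $U^0$ to $Q(0)$ satisfies \eqref{class}. The first two terms are thus bounded by Theorem \ref{stab} and \eqref{N1}. Since $m \geq 6$, \eqref{orbit} shows that the last integrand has $H^1$-norm at most $KR$. Adding \eqref{N2}, we get, for $0 \leq \tau \leq T$,
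\begin{align*}
\| U(\tau) - S_\tau U^0 \|_{L^\infty} & \lesssim \Lambda \eps^2 \ell (1 + \tau),\\
\| U(\tau) - S_\tau U^0 \|_{L^2} & \lesssim R \eps^2 \ell (1 + \tau) \log(1 + R + \tau).
\end{align*}
It remains to undo the scaling. We have
$$(\sU^+ - \boU^+)(x, s) = \Lambda^2 \big( U(\tau) - S_\tau U^0 \big)(\Lambda \ell x), \qquad \eps^2 \ell (1 + \tau) \leq \Lambda^5 a \ell^2 (1 + s),$$
and $\log(1 + R + \tau) \lesssim \Lambda \log(2 + s)$. Since $\Lambda^8 \leq \ell^\gamma$, estimates \eqref{errinf} and \eqref{err2} follow. \qed

\begin{proof}[Proof of Corollary \ref{bore}]
Here $\sU^+(\cdot, 0) = \phi$ and $\sU^-(\cdot, 0) = 0$. We apply Theorem \ref{main} with $\gamma = \delta$. We have $a \ell^2 = (aL)^2 \leq a^{2\delta}$ and $\ell^\delta \leq a^{-\delta/2}$. Hence \eqref{times} holds for $|s| \leq a^{-\delta/2}$, and the errors are at most $K a^\delta |\log a|$.
\end{proof}

\end{document}
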